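\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\def\E{{\mathcal{E}}}
\def\M{{\mathcal{M}}}
\def\O{{\mathcal{O}}}
\def\V{{\mathcal{V}}}
\def\P{{\mathbb{P}}}
\def\Q{{\mathbb{Q}}}
\def\b{{\mathfrak{b}}}
\def\m{{\mathfrak{m}}}
\def\ol{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Effective semipositivity in positive characteristics]{Effective semipositivity of pluricanonical direct images in positive characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification}: 14D06, 14G17, 14C20.}
\thanks{\emph{Keywords}: semipositivity; positive characteristics; Frobenius stable sections; $F$-pure singularities.}

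\begin{abstract}
Let $f:X\to Y$ be a fibration from a smooth projective variety to a smooth projective curve in characteristic $p>0$, whose geometric generic fiber is a normal $F$-pure $n$-fold. Assume that $K_{X/Y}$ is $f$-ample. We prove that $f_*\omega_{X/Y}^m$ is nef for all $m\ge m(n)$, where $m(n)$ is explicit and depends only on $n$. We also show, in every characteristic $p$, that any such bound grows at least linearly in $n$.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

By a {\it fibration} we mean a projective morphism of varieties $f:X\to Y$ with $f_*\O_X=\O_Y$. A vector bundle $\E$ on a projective variety $Y$ is {\it nef} if, for every morphism $h:C\to Y$ from a smooth projective curve, every quotient line bundle of $h^*\E$ has nonnegative degree.

In characteristic zero, for a fibration from a smooth projective variety to a curve, $f_*\omega_{X/Y}^m$ is nef for every $m\ge1$ (\cite{Fuj78,Kaw82}). Over a base of higher dimension it is weakly positive (\cite{Vie83}). These results underlie the study of Iitaka's conjecture and of the projectivity of moduli spaces.

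In positive characteristics both the exponent and the singularities of the fibers have to be restricted. Moret-Bailly \cite{MB81} found a semistable family of curves with $f_*\omega_{X/Y}$ not nef. For Raynaud's surfaces, whose general fibers have cusps, nefness fails for all $m$ (\cite{Ray78,Xie10}). On the other hand, Patakfalvi \cite{Pat14} proved that $f_*\omega_{X/Y}^m$ is nef for $m\gg0$ if the fibers are $F$-pure and canonically polarized. His threshold comes from asymptotic vanishing and depends on the family. This leaves the following question (cf.\ the last section of \cite{Pat14}).

\begin{ques}\label{ques}
Let $f:X\to Y$ be a family of $F$-pure canonically polarized varieties. Is there an effective bound on $m$ beyond which $f_*\omega_{X/Y}^m$ is nef? Is it nef for all $m\ge2$?
\end{ques}

The closest earlier results are the following. Here $S^0$ denotes the space of Frobenius stable sections (Sec.~\ref{sec:trace}).
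\begin{itemize}
\item[(i)] For families of nodal curves, $m\ge2$ suffices (\cite[4.3]{Kol90}, see also \cite[Theorem 1.2]{Ej17}).
\item[(ii)] In any dimension, it suffices to have $S^0(X_{\ol\eta},mK_{X_{\ol\eta}})=H^0(X_{\ol\eta},mK_{X_{\ol\eta}})$ on the geometric generic fiber (\cite{Pat14,Ej17}). For the positivity of the Frobenius stable part alone, see \cite{PSZ18,Zha19}.
\item[(iii)] For complete intersections, the dual problem of injectivity of Frobenius on local cohomology has effective answers in terms of the equations (\cite{Can16}).
\end{itemize}

This paper answers both parts of Question \ref{ques}. For $n\ge1$ put
$$m(n)=(n+2)^{4^n(n+1)^{3n}}.$$

\begin{thm}\label{mth}
Let $f:X\to Y$ be a fibration from a normal projective variety to a smooth projective curve, over an algebraically closed field of characteristic $p>0$. Let $\Delta$ be an effective $\Q$-divisor and $r$ a positive integer prime to $p$ such that $L=r(K_{X/Y}+\Delta)$ is Cartier and $f$-ample. Assume that $X_{\ol\eta}$ is normal of dimension $n\ge 1$ and that $(X_{\ol\eta},\Delta_{\ol\eta})$ is sharply $F$-pure. Then
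$$f_*\O_X(mL)\ \text{is nef for every}\ m\ge m(n).$$
If $|\theta L_{\ol\eta}|$ is base point free for an integer $\theta\ge1$, then the same holds for every $m\ge2(n+1)^2\theta$.
\end{thm}

The bound involves neither $p$ nor the volume of the fibers. It has to involve the dimension, so the second part of the question has a negative answer.

\begin{thm}\label{mth2}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $m\ge2$ and $n\ge6m+2p-8$. Then there is a fibration $f:X\to\P^1$ from a smooth projective $(n+1)$-fold over $k$ such that
\begin{itemize}
\item[(1)] the general fiber is smooth, and every fiber is normal and $F$-pure;
\item[(2)] $K_{X/\P^1}$ is ample and base point free;
\item[(3)] $f_*\omega_{X/\P^1}^m$ is not nef.
\end{itemize}
\end{thm}

For fixed $p$ and fibers with base point free canonical system, the optimal threshold therefore lies between a linear and a quadratic function of $n$. We do not determine its exact order, and $m(n)$ is surely far from optimal.

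Over bases of any dimension we get the following.

\begin{cor}\label{mcor}
Let $m\ge m(n)$.

(1) Let $f:X\to Y$ be a flat projective morphism to a projective variety, whose geometric fibers are Gorenstein and $F$-pure of pure dimension $n$. If $\omega_{X/Y}$ is $f$-ample, then $f_*\omega_{X/Y}^m$ is a nef vector bundle, compatible with base change.

(2) Let $f:X\to Y$ be a fibration between smooth projective varieties. If $X_{\ol\eta}$ is $F$-pure of dimension $n$ and $K_{X_{\ol\eta}}$ is ample, then $f_*\omega_{X/Y}^m$ is weakly positive.
\end{cor}

Let us describe the proofs. In view of (ii), Theorem \ref{mth} is a problem on a single fiber. Multiplication by a Frobenius stable section kills higher cohomology. Together with a Koszul complex, this gives $S^0=H^0$ beyond $2(n+1)^2\theta$ whenever $|\theta L|$ is free. It remains to bound the least such $\theta$. In characteristic $p$, freeness bounds of this kind were known for smooth surfaces (\cite{DF15}); see \cite{Ros26} for the situation in higher dimension. We show that if $\theta$ is too large, then $|(\theta-1)L|$ is free as well. Here we use two known ideas: the specialization of very singular divisors from smooth points, due to Angehrn and Siu \cite{AS95}, and the construction of adjoint sections from jets by the trace map, due to Musta\c{t}\u{a} and Schwede \cite{MS14}.

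For Theorem \ref{mth2} we divide by a pencil of vector fields, as Moret-Bailly does. Our vector fields act on complete intersections and are twisted by an ample line bundle. A periodic exact sequence then carries a section up to the top cohomology, much as in Ellingsrud and Skjelbred's study of modular invariants \cite{ES80}. Because of the twist, the resulting class lies in $R^nf_*\omega_{X/\P^1}^{1-m}$ with $m$ proportional to $n$.

\textbf{Notation and Conventions:} The base field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral. We write $X_{\ol\eta}$ for the geometric generic fiber of $f:X\to Y$, and $F^e$ or $F^e_X$ for the $e$-th iterate of the absolute Frobenius of $X$. For a Cartier divisor $M$ on a projective scheme $Z$ we abbreviate $H^i(Z,\O_Z(M))$ to $H^i(M)$.

\section{Preliminaries}\label{section:pre}

This section collects the facts on trace maps and positivity that we need.

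\subsection{Frobenius stable sections}\label{sec:trace}
We refer to \cite{Sch14} and \cite[Sec.~2--3]{Ej17}. A {\it pair} $(Z,\Delta)$ will mean one of the following:
\begin{itemize}
\item a normal projective variety with an effective $\Q$-divisor, such that $r(K_Z+\Delta)$ is Cartier for some $r$ prime to $p$;
\item a reduced equidimensional Gorenstein projective scheme, with $\Delta=0$ and $r=1$.
\end{itemize}
Put $D=K_Z+\Delta$ and fix a power $q>1$ of $p$ with $r\mid q-1$. The letter $Q=p^e$ always denotes a power of $q$. The trace of Frobenius gives maps
$$\phi_Q:F^e_*\O_Z((1-Q)D)\to\O_Z,$$
and the pair is {\it sharply $F$-pure} if they are surjective. When $\Delta=0$ we say that $Z$ is {\it $F$-pure}. Twisting by a Cartier divisor $M$ gives additive maps
$$\phi_Q:H^0(QM-(Q-1)D)\to H^0(M),\qquad \phi_Q(s^Q\tau)=s\,\phi_Q(\tau).$$
Their images decrease as $Q$ grows. The image for $Q\gg0$ is denoted by $S^0(M)$, or by $S^0(Z,M)$.

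\subsection{Vanishing and regularity}
\begin{thm}\label{thm:van}
Let $Z$ be a projective scheme, $H$ an ample Cartier divisor and $\mathcal F$ a coherent sheaf on $Z$.

(1) \emph{(\cite{Fuj83})} There is $j_0$ such that $H^i(Z,\mathcal F(jH+P))=0$ for all $i>0$, all $j\ge j_0$ and all nef Cartier divisors $P$.

(2) \emph{(Mumford, see \cite[Theorem 1.8.5]{Laz04})} Assume that $|H|$ is base point free and that $H^i(Z,\mathcal F(-iH))=0$ for all $i>0$. Then $\mathcal F$ is globally generated, and $H^0(Z,\mathcal F)\otimes H^0(H)\to H^0(Z,\mathcal F(H))$ is surjective.
\end{thm}

Part (2) of the next lemma is the argument of Keeler \cite{Kee08} and Schwede \cite{Sch14}.

\begin{lem}\label{lem:kill}
Let $(Z,\Delta)$ be a sharply $F$-pure pair of dimension $n$, and $L$ an ample Cartier divisor such that $L-(K_Z+\Delta)$ is nef.

(1) Let $\sigma\in S^0(aL)$ and $j\ge2$. Then the multiplication map
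$$\sigma:H^i((j-a)L)\to H^i(jL)$$
is zero for $i>0$, and has image in $S^0(jL)$ for $i=0$.

(2) If $|\theta L|$ is base point free and $a\ge n\theta+2$, then $S^0(aL)$ generates $\O_Z(aL)$.
\end{lem}
\begin{proof}
Put
\begin{equation}\label{eq:M}
M_{Q,j}=QjL-(Q-1)D=(Q(j-1)+1)L+(Q-1)(L-D).
\end{equation}
For fixed $j\ge2$ and $Q\gg0$, this divisor has no higher cohomology by Theorem \ref{thm:van} (1).

(1) Write $\sigma=\phi_Q(\tau)$ with $Q\gg0$. Multiplication by $\sigma$ is the composite
$$\O_Z((j-a)L)\xrightarrow{\,s\mapsto s^Q\tau\,}F^e_*\O_Z(M_{Q,j})\xrightarrow{\ \phi_Q\ }\O_Z(jL),$$
and both assertions follow.

(2) We have $(F^e_*\O_Z(M_{Q,a}))(-i\theta L)=F^e_*\O_Z(M_{Q,a-i\theta})$, and $a-i\theta\ge2$ for $i\le n$. So $F^e_*\O_Z(M_{Q,a})$ is globally generated for $Q\gg0$, by Theorem \ref{thm:van} (2). This sheaf surjects onto $\O_Z(aL)$.
\end{proof}

\subsection{Vector bundles on curves}
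For a nonzero vector bundle $\E$ on a smooth projective curve $Y$, let
$$\lambda(\E)=\inf\frac{\deg\mathcal Q}{\deg h},$$
where $h:C\to Y$ runs over the finite morphisms from smooth projective curves and $\mathcal Q$ over the quotient line bundles of $h^*\E$. This is a real number, and $\E$ is nef if and only if $\lambda(\E)\ge0$. We use three standard properties.
\begin{itemize}
\item[(a)] $\lambda(h^*\E)=\deg h\cdot\lambda(\E)$. In particular $\lambda(F_Y^{e*}\E)=p^e\lambda(\E)$.
\item[(b)] If $\E\to\E'$ is generically surjective, then $\lambda(\E')\ge\lambda(\E)$.
\item[(c)] $\lambda(\E\otimes\E')\ge\lambda(\E)+\lambda(\E')$.
\end{itemize}
The last one holds because tensor products of nef bundles are nef (\cite{Bar71}).

\subsection{Nefness of direct images}
The following criterion is essentially due to Patakfalvi \cite{Pat14} and Ejiri \cite{Ej17}. We give a proof in the form that we use.

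\begin{prop}\label{prop:nef}
Let $(X,\Delta)$ be a pair and $f:X\to Y$ a flat morphism to a smooth projective curve, such that $(X_{\ol\eta},\Delta_{\ol\eta})$ is again a pair. Assume that $L=r(K_{X/Y}+\Delta)$ is $f$-ample. Let $m\ge1$ be such that $|mL_{\ol\eta}|$ is base point free and
$$S^0(X_{\ol\eta},mL_{\ol\eta})=H^0(X_{\ol\eta},mL_{\ol\eta}).$$
Then $f_*\O_X(mL)$ is nef.
\end{prop}
\begin{proof}
Write $\E_j=f_*\O_X(jL)$. Let $X'$ be the base change of $X$ by $F_Y^e$. The trace of the relative Frobenius $F^e_{X/Y}:X\to X'$ is a map
$$F^e_{X/Y*}\O_X((1-Q)(K_{X/Y}+\Delta))\to\O_{X'}$$
which induces $\phi_Q$ on the geometric generic fiber (\cite[Sec.~2]{PSZ18}, \cite[Sec.~2.3]{Ej17}). Twist it by the pullback of $mL$ and push forward. Since $F_Y^e$ is flat, we obtain
$$\E_{m_Q}\to F_Y^{e*}\E_m,\qquad m_Q=Qm-\frac{Q-1}{r}.$$
This map is generically surjective by the assumption on $S^0$.

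Since $|mL_{\ol\eta}|$ is base point free, Serre vanishing gives $j_0$ such that $\E_m\otimes\E_j\to\E_{m+j}$ is generically surjective for $j\ge j_0$. If $m=r=1$, then $m_Q=1$ and $Q\lambda(\E_1)\ge\lambda(\E_1)$, so we are done. Otherwise, for $Q\gg0$ write $m_Q=am+j$ with $j_0\le j<j_0+m$. Then $\E_m^{\otimes a}\otimes\E_j\to F_Y^{e*}\E_m$ is generically surjective, so
$$Q\lambda(\E_m)\ge a\lambda(\E_m)+\lambda(\E_j).$$
The last term is bounded, and $a/Q$ tends to $1-\frac1{rm}$. Dividing by $Q$ and passing to the limit gives $\lambda(\E_m)\ge0$.
\end{proof}

\section{Proof of Theorem \ref{mth}}\label{section:proof}

We first prove the required statement on one fiber.

\begin{prop}\label{prop:fiber}
Let $(Z,\Delta)$ be a sharply $F$-pure pair of dimension $n\ge1$ over an algebraically closed field of characteristic $p$. Let $L$ be an ample Cartier divisor such that $L-(K_Z+\Delta)$ is nef, and let $\theta$ be the least positive integer for which $|\theta L|$ is base point free. Put $c=2(n+1)^2$.

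(1) For $j\ge c\theta$ the system $|jL|$ is base point free, $H^i(jL)=0$ for $i>0$, and $S^0(jL)=H^0(jL)$.

(2) We have $c\theta\le m(n)$.
\end{prop}
\begin{proof}
\underline{Step 1:} We prove (1). Put $a=n\theta+2$. By Lemma \ref{lem:kill} (2), $|jL|$ is base point free for $j\ge a$, and there are $\sigma_0,\dots,\sigma_n\in S^0(aL)$ without common zero. Their Koszul complex
$$0\to\mathcal K_{n+1}\to\cdots\to\mathcal K_1\to\O_Z(jL)\to0,\qquad \mathcal K_s=\O_Z((j-sa)L)^{\oplus\binom{n+1}{s}},$$
is exact. We show by descending induction on $i=n,\dots,0$ that
$$H^i(Z,\mathcal K_1)\to H^i(jL)\ \text{ is surjective for }\ j\ge2+2(n-i)a.$$
By Lemma \ref{lem:kill} (1), this statement gives $H^i(jL)=0$ if $i>0$, and $S^0(jL)=H^0(jL)$ if $i=0$.

Surjectivity holds once $H^{i+s-1}(Z,\mathcal K_s)=0$ for all $s\ge2$. This is clear if $i+s-1>n$. Otherwise it follows from the induction hypothesis, since for $s\ge2$
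$$j-sa\ge2+2(n-i)a-sa\ge2+2(n-(i+s-1))a.$$
As $2+2na=2n^2\theta+4n+2\le c\theta$, assertion (1) follows.

For the rest of the proof put
$$b=c+n,\qquad B=b\theta L,\qquad N=2nb,\qquad \ell=\binom{n+N-1}{n}.$$
Then $N\le4(n+1)^3$ and $\ell\le N^n$, so $(n+2)^\ell\le m(n)$. Also $4c\le m(n)$. If (2) fails, we therefore have
\begin{equation}\label{eq:large}
\theta\ge5\qquad\text{and}\qquad b\theta>(n+2)^\ell.
\end{equation}
We assume \eqref{eq:large} and show that $|(\theta-1)L|$ is base point free, which contradicts the choice of $\theta$.

\underline{Step 2:} We show that every subspace $V\subset H^0(B)$ of codimension at most $\ell$ has finite base locus.

Put $H=\theta L$. By (1) and Theorem \ref{thm:van} (2), the map $H^0(jH)\otimes H^0(H)\to H^0((j+1)H)$ is surjective for $j\ge b$. Hence $\mathrm{Sym}^sH^0(B)\to H^0(sB)$ is surjective for all $s\ge1$. So $B$ embeds $Z$ in $\P=\P(H^0(B))$, and the ideal sheaf $\mathcal I$ satisfies $H^1(\P,\mathcal I(s))=0$ for $s\ge1$. By (1) we also have $H^i(\P,\mathcal I(s))=0$ for $i\ge2$ and $s\ge1$. Since $\dim Z=n$, it follows that
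$$H^i(\P,\mathcal I(n+2-i))=0\quad\text{for all } i>0.$$
Thus $Z$ is cut out by forms of degree $n+2$.

The base locus of $V$ is $Z\cap\Lambda$ for a linear subspace $\Lambda\subset\P$ of dimension less than $\ell$. It is cut out in $\Lambda$ by forms of degree $n+2$. By B\'ezout's theorem (\cite[Example 12.3.1]{Ful98}), each of its irreducible components has degree at most $(n+2)^\ell$. But a subvariety $\Gamma\subset Z$ of dimension $d>0$ has degree $(b\theta)^d(L^d\cdot\Gamma)\ge b\theta$. By \eqref{eq:large} the base locus is finite.

\underline{Step 3:} Fix a closed point $x\in Z$. We construct a subspace $V\subset H^0(B)$ of codimension at most $\ell$, whose base ideal $\b$ satisfies
\begin{equation}\label{eq:limit}
\phi_Q\bigl(F^e_*(\b^h\cdot\O_Z((1-Q)D))\bigr)\subset\m_x\qquad\text{whenever }Nh\ge nQ.
\end{equation}

As $Z$ is reduced, there are a smooth affine curve $C$, a point $0\in C$ and a morphism $\gamma:C\to Z$ such that $\gamma(0)=x$ and $\gamma(C\setminus0)$ lies in the smooth locus. We may assume that $\gamma(C)$ lies in an affine open set $\mathrm{Spec}\,A$ on which $B$ and $(q-1)D$ are trivial. There $\phi_Q$ is an additive map $A\to A$ with $\phi_Q(u^Qv)=u\phi_Q(v)$.

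Over $C\setminus0$, evaluate $H^0(B)\otimes\O_C$ in the pullback of the bundle of $(N-1)$-jets of $B$, which has rank $\ell$. The kernel extends to a sub-bundle $\V\subset H^0(B)\otimes\O_C$ of corank at most $\ell$. Let $V$ be its fiber at $0$. For $t\ne0$, the elements of the fiber at $t$ vanish to order at least $N$ at $\gamma(t)$.

Take $u\in A$ and $s_1,\dots,s_h\in V$, and extend the $s_i$ to sections $s_i(t)$ of $\V$. Write
$$g_t=u\,s_1(t)\cdots s_h(t)=\sum_i\alpha_i(t)u_i,\qquad\alpha_i\in\O(C),\ u_i\in A.$$
Then
$$\psi(t):=\bigl(\phi_Q(g_t)(\gamma(t))\bigr)^Q=\sum_i\alpha_i(t)\,\bigl(\phi_Q(u_i)(\gamma(t))\bigr)^Q$$
is a regular function on $C$. For $t\ne0$ the ideal $\m=\m_{\gamma(t)}$ is locally generated by $n$ elements, so $g_t\in\m^{Nh}\subset\m^{[Q]}$. Since $\phi_Q(\m^{[Q]})\subset\m$, we get $\psi(t)=0$. Hence $\psi(0)=0$, which proves \eqref{eq:limit}.

\underline{Step 4:} Put $j=\theta-1$ and $h=\lceil nQ/N\rceil$. By \eqref{eq:M},
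$$M_{Q,j}=hB+a_QL+(Q-1)(L-D),\qquad a_Q=Q(\theta-2)+1-hb\theta.$$
The ratio $a_Q/Q$ tends to $\theta/2-2$, which is positive by \eqref{eq:large}.

Let $\mu:Z'\to Z$ be the blowing up of $\b$, with $\b\O_{Z'}=\O_{Z'}(-E)$. The divisor $\mu^*B-E$ is base point free and $\mu$-ample, so $\mu^*(B+L)-E$ is ample. The divisor $\mu^*M_{Q,j}-hE$ is the sum of $\min\{h,a_Q\}$ times this ample divisor and a nef divisor. By Theorem \ref{thm:van} (1) it has no higher cohomology for $Q\gg0$. For $h\gg0$ we have $\mu_*\O_{Z'}(-hE)=\b^h$, and the higher direct images vanish. Therefore
$$H^1(Z,\b^h\otimes\O_Z(M_{Q,j}))=0\qquad\text{for }Q\gg0.$$

By sharp $F$-purity there is a germ $\tau_0$ of $\O_Z(M_{Q,j})$ at $x$ such that $\phi_Q(\tau_0)$ generates $\O_Z(jL)$ at $x$. By Step 2 the sheaf $\O_Z/\b^h$ has finite support. So the above vanishing gives $\tau\in H^0(M_{Q,j})$ congruent to $\tau_0$ modulo $\b^h$ at $x$. By \eqref{eq:limit}, the section $\phi_Q(\tau)\in H^0(jL)$ does not vanish at $x$. As $x$ was arbitrary, $|(\theta-1)L|$ is base point free. This contradiction proves (2).
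\end{proof}

Now let the notation be as in Theorem \ref{mth}. On $X_{\ol\eta}$ the divisor
$$L_{\ol\eta}-(K_{X_{\ol\eta}}+\Delta_{\ol\eta})=\Bigl(1-\frac1r\Bigr)L_{\ol\eta}$$
is nef. By Proposition \ref{prop:fiber}, the assumptions of Proposition \ref{prop:nef} hold in both ranges of $m$. This proves Theorem \ref{mth}.

\begin{proof}[Proof of Corollary \ref{mcor}]
(1) By Proposition \ref{prop:fiber}, $\omega_{X/Y}^m$ has no higher cohomology on any geometric fiber. So $f_*\omega_{X/Y}^m$ is a vector bundle compatible with base change. To test nefness we may thus assume that $Y$ is a smooth projective curve. Then $X$ is reduced and Gorenstein, and Propositions \ref{prop:nef} and \ref{prop:fiber} apply.

(2) The fiber $X_{\ol\eta}$ is reduced and Gorenstein, so $f$ is separable. By \cite[Theorem 1.1]{Ej17}, if the canonical ring of $X_{\ol\eta}$ is finitely generated and $S^0(X_{\ol\eta},jK_{X_{\ol\eta}})=H^0(X_{\ol\eta},jK_{X_{\ol\eta}})$ for all $j\ge m_0$, then $f_*\omega_{X/Y}^j$ is weakly positive for all $j\ge m_0$. By Proposition \ref{prop:fiber} we can take $m_0=m(n)$.
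\end{proof}

\begin{rem}
Let $Z$ be a smooth projective $n$-fold and $A$ an ample divisor. Then $L=K_Z+(n+2)A$ is ample by Mori's cone theorem, so $|m(n)L|$ is base point free by Proposition \ref{prop:fiber}. This is the positive characteristic case of a conjecture of Murayama, stated in \cite[Conjecture 1.1]{Ros26}.
\end{rem}

\section{Proof of Theorem \ref{mth2}}\label{section:example}

Let $s$ be the least integer with $s\ge3(m-1)$ and $s\equiv-1\pmod p$. Then $2s\le6m+2p-8$. Taking the product of $X$ with a curve of genus two preserves properties (1)--(3), so we may assume $n=2s$. Put $N=n+2$, which is divisible by $p$. Choose an integer $\delta$ such that
$$d:=p\delta-1\ge\max\{8p,2m\}.$$

\underline{Step 1:} We construct the ambient family. Let
$$T=k[x_0,\dots,x_N,t_0,t_1]\supset T'=k[x_0^p,\dots,x_N^p,t_0,t_1],$$
where $T$ is the bigraded coordinate ring of $P=\P^N\times\P^1$. Take general forms $b_{0j},b_{1j}$ of degree $\delta$ in the $x_i$, and put
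$$b_j=t_0b_{0j}^p+t_1b_{1j}^p\in T',\qquad v=\sum_{j=0}^Nb_j\frac{\partial}{\partial x_j},\qquad w_{jl}=x_jb_l-x_lb_j.$$
The derivation $v$ is $T'$-linear of bidegree $(d,1)$, and $v^p=0$. The $w_{jl}$ have bidegree $(d+2,1)$ and are killed by $v$.

Let $\Sigma\subset P$ be the common zero locus of the $w_{jl}$. It consists of the points where the vector $(b_j)$ is a multiple of $(x_j)$. At each point of $P$ this is a condition of codimension $N$ on the $b_{ij}$. Hence $\dim\Sigma\le1$.

The complement $P^\circ=P\setminus\Sigma$ is covered by the affine open sets $U=\{x_it_\epsilon b_lw\ne0\}$, where $\epsilon\in\{0,1\}$ and $w$ is one of the $w_{jl'}$. Let $T_U$ and $T_U'$ be the localizations of $T$ and $T'$ at $x_i^pt_\epsilon b_lw^p$. Let $R_U\subset T_U$ be the $T_U'$-algebra generated by all the $w_{jl'}$, and put $u=x_l/b_l$. Then $v(u)=1$, $u^p\in R_U$ and $x_j=w_{jl}/b_l+ub_j$. It follows that
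\begin{equation}\label{eq:local}
T_U=\bigoplus_{\nu=0}^{p-1}R_U\,u^\nu,\qquad v=\frac{d}{du},\qquad R_U=\ker v.
\end{equation}

Let $W$ be the scheme with underlying space $P^\circ$ and structure sheaf $\ker(v:\O\to\O(d,1))$, and let $\pi:P^\circ\to W$ be the natural morphism. Define $\O_W(a,b)$ as the kernel of $v$ on $\O_{P^\circ}(a,b)$. The ring $R_U$ contains the units $w/(x_i^{d+1}t_\epsilon)$ and $t_\epsilon$, of bidegrees $(1,0)$ and $(0,1)$. So the $\O_W(a,b)$ are line bundles, additive in $(a,b)$, and they pull back to $\O_{P^\circ}(a,b)$. By \eqref{eq:local}, $\pi$ is finite and flat of degree $p$. Thus $W$ is smooth over $\P^1$, because $P^\circ$ is. Also by \eqref{eq:local}, there are exact sequences of vector bundles
\begin{equation}\label{eq:four}
\begin{split}
0\to\O_W(a,b)\to\pi_*\O(a,b)&\xrightarrow{\ v\ }\pi_*\O(a+d,b+1)\\
&\xrightarrow{v^{p-1}}\O_W(a+pd,b+p)\to0.
\end{split}
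\end{equation}

The sections $x_i^p$ and $t_\epsilon$ define a morphism $\rho:W\to\P^N\times\P^1$, finite onto an open subset. The $w_{jl}$ define a morphism $W\to\P^M$. Elements of $T_U'$ have first degree divisible by $p$, while $d+2\equiv1\pmod p$. So the part of bidegree $(0,0)$ of $R_U$ is generated by that of $T_U'$ and the ratios $w_{jl}/w$. Hence
\begin{equation}\label{eq:imm}
W\to\P^M\times\P^N\times\P^1\ \text{ is surjective on local rings.}
\end{equation}

\underline{Step 2:} We show that
\begin{equation}\label{eq:can}
\omega_{W/\P^1}\cong\O_W\bigl((p-1)d-N-1,\ p-1\bigr).
\end{equation}
The spectra of the $T_U$ and of the $R_U$ glue to $\mathbb G_m^2$-torsors $\hat P\to P^\circ$ and $\hat W\to W$. All differentials in this step are relative to $\mathrm{Spec}\,k[t_0,t_1]$, over which both torsors are smooth. Locally $\hat P$ is given over $\hat W$ by an equation $u^p=z$, so $\mathrm dz$ vanishes nowhere. Complete $z$ locally to \'etale coordinates $z,y_1,\dots,y_N$ on $\hat W$. Then $u,y_1,\dots,y_N$ are \'etale coordinates on $\hat P$, and $v=\partial/\partial u$.

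The Lie derivative of $\Omega=\mathrm dx_0\wedge\dots\wedge\mathrm dx_N$ along $v$ is zero, since $\partial b_j/\partial x_j=0$. Hence $\Omega=g\,\mathrm du\wedge\mathrm dy$ for a unit $g$ on $\hat W$, where $\mathrm dy=\mathrm dy_1\wedge\dots\wedge\mathrm dy_N$. Consider the form
$$\Omega_W=\mathrm dz\wedge g\,\mathrm dy.$$
It does not depend on the choices. Indeed, a solution of $v(u)=1$ is unique up to a function on $\hat W$, and adding such a function changes $z$ by a $p$-th power. Moreover $g\,\mathrm dy$ is determined modulo $\mathrm dz$ by its pullback, which is the contraction of $\Omega$ with $v$. So $\Omega_W$ is a nowhere vanishing top form on $\hat W$. It is homogeneous of bidegree
$$-p(d,1)+(d,1)+(N+1,0),$$
and this gives \eqref{eq:can}.

\underline{Step 3:} We define $X$ and prove (1) and (2). Write
$$sd=(m-1)\kappa+j,\qquad0\le j\le m-2.$$
Then $\kappa\ge3d$. The integer $p\kappa+N+1-(p-1)d$ is divisible by $p$, and it is at least $(2p+1)d\ge2p(d+4)$. So we can write
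$$p\kappa+N+1-(p-1)d=e_1+e_2,\qquad e_i=p(d+2+h_i),\quad h_i\ge2.$$
Let $\Lambda_i\subset T_{(e_i,p)}$ be the span of $T'_{(e_i,p)}$ and of the products of $p$ of the $w_{jl}$ with $h_i$ of the $x_l^p$. Its elements are sections of $\O_W(e_i,p)$. The system $\Lambda_i$ has the following properties.
\begin{itemize}
\item It has no base point on $P$, as it contains $T'_{(e_i,p)}$.
\item It generates $2$-jets on every fiber $W_t$, by \eqref{eq:imm} and since $p,h_i\ge2$.
\item It generates $1$-jets on $W$, since in addition $T'_{(e_i,p)}$ contains a local equation of the fiber through any given point.
\end{itemize}

Take general $g_i\in\Lambda_i$. Since $\dim\Sigma\le1$, the subscheme $\tilde X=\{g_1=g_2=0\}\subset P$ does not meet $\Sigma$. So $\tilde X=\pi^{-1}(X)$ for
$$X=\{g_1=g_2=0\}\subset W.$$
The restriction of $\rho$ to $X$ is a finite morphism to $\P^N\times\P^1$, so $X$ is projective. It is smooth of dimension $n+1$, because the $\Lambda_i$ generate $1$-jets. Let $f:X\to\P^1$ be the projection.

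To describe the fibers, we count conditions on the $2$-jets of $g_1,g_2$ along $W_t$ at a point, recalling that $\dim W=N+1$. The vanishing of both values and both differentials has codimension $2N+2$, so it does not occur. The vanishing of both values, with differentials of rank one, has codimension $N+1$, so it occurs at finitely many points. At such a point $X_t$ is a hypersurface in a smooth $(n+1)$-fold. It is a further nontrivial condition that the quadratic part of its equation $g$ be the square of a linear form, so this does not occur. In suitable coordinates the quadratic part is therefore $y_1y_2+G(y_3,\dots,y_{n+1})$. Then $(y_1y_2)^{p-1}$ appears in $g^{p-1}$, and $X_t$ is $F$-pure by Fedder's criterion \cite{Fed83}.

So every fiber is $F$-pure of dimension $n$ with at most isolated hypersurface singularities, hence normal, and all but finitely many fibers are smooth. Each $X_t$ is homeomorphic to the complete intersection $\tilde X_t\subset\P^N$, hence connected. Thus $f$ is a fibration satisfying (1). By \eqref{eq:can} and adjunction,
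\begin{equation}\label{eq:omega}
\omega_{X/\P^1}\cong\O_X(p\kappa,3p-1)\cong\rho^*\O(\kappa,3p-1)|_X,
\end{equation}
which proves (2).

\underline{Step 4:} We prove (3). As the $\tilde X_t$ are complete intersections of dimension $n$,
\begin{equation}\label{eq:ci}
R^\nu f_*\pi_*\O_{\tilde X}(a,b)=0\quad\text{if }0<\nu<n,\text{ or if }\nu=0\text{ and }a<0.
\end{equation}
For $0\le i\le s$ put $\M_i=\O_X(pj-ipd,-ip)$. For $i\ge1$, restricting \eqref{eq:four} to $X$ gives exact sequences
$$0\to\M_i\to\mathcal A_i\to\mathcal C_i\to0,\qquad0\to\mathcal C_i\to\mathcal B_i\to\M_{i-1}\to0,$$
where
$$\mathcal A_i=\pi_*\O_{\tilde X}(pj-ipd,-ip),\qquad\mathcal B_i=\pi_*\O_{\tilde X}(pj-ipd+d,1-ip).$$
By \eqref{eq:ci} we have $R^{2i-2}f_*\mathcal B_i=0$ and $R^{2i-1}f_*\mathcal A_i=0$ for $1\le i\le s$. For $i=1$ the first equality uses $pj<(p-1)d$, which holds since $d\ge2m$. The connecting maps
$$R^{2i-2}f_*\M_{i-1}\to R^{2i-1}f_*\mathcal C_i\to R^{2i}f_*\M_i$$
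are therefore injective. The line bundle $\M_0$ is globally generated, so it has a nonzero section. Composing all these maps, we get injections
$$\O_{\P^1}\hookrightarrow f_*\M_0\hookrightarrow R^nf_*\M_s.$$

By \eqref{eq:omega} and the choice of $\kappa$ and $j$,
$$\M_s=\O_X(-(m-1)p\kappa,-ps)\cong\omega_{X/\P^1}^{1-m}\otimes f^*\O_{\P^1}(-\beta),$$
where
$$\beta=ps-(m-1)(3p-1)\ge m-1>0.$$
So $\O_{\P^1}(\beta)$ injects into $R^nf_*\omega_{X/\P^1}^{1-m}$. By relative duality, the dual of the latter sheaf is $f_*\omega_{X/\P^1}^m$. We obtain a nonzero map
$$f_*\omega_{X/\P^1}^m\to\O_{\P^1}(-\beta).$$
Its image is a quotient line bundle of negative degree. Hence $f_*\omega_{X/\P^1}^m$ is not nef, and the proof is complete.

\end{document}
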